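# Finite-time blow-up and quantized collapse for the fully parabolic Keller–Segel system on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the fully parabolic Keller–Segel system on an arbitrary compact surface, with no symmetry assumption. Every solution with sufficiently negative energy blows up in finite time. When the surface has a boundary, the critical mass for finite-time blow-up is therefore exactly $4\pi$, as conjectured by Nagai, Senba and Suzuki for planar domains. Every finite-time singularity consists of finitely many Dirac masses, which are multiples of $8\pi$ in the interior and of $4\pi$ on the boundary. Every global solution is bounded unless its total mass is quantized.

## 1. Introduction

Let $(\Sigma,g)$ be a compact connected smooth Riemannian surface, with or without boundary. The main example is the closure of a smooth bounded planar domain. For $\tau,\beta>0$ consider

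$$u_t=\Delta u-\operatorname{div}(u\nabla v),\qquad \tau v_t=\Delta v-\beta v+u,\qquad \partial_\nu u=\partial_\nu v=0\ \text{ on }\partial\Sigma. \tag{1.1}$$

The initial data are nonnegative, with $0\not\equiv u_0\in C^0$ and $v_0\in W^{1,q}$ for some $q>2$. By the standard local theory there is a unique maximal solution on an interval $[0,T)$. It is smooth and positive for $t>0$, and $u$ is unbounded if $T<\infty$. The mass $m=\int u$ is conserved, and $F'=-D$, where

$$F=\int\Big(u\log u-uv+\tfrac12|\nabla v|^2+\tfrac\beta2v^2\Big),\qquad D=\int\Big(u|\nabla(\log u-v)|^2+\tau v_t^2\Big).$$

Put $\varrho(x)=8\pi$ in the interior and $\varrho(x)=4\pi$ on $\partial\Sigma$, and let $m_c=\min\varrho$.

Ahmedou, Bartsch and Hu [1] construct steady states of (1.1) that concentrate to $\sum_j\varrho(x_j)\delta_{x_j}$ at stable critical points of

$$\mathcal F(x_1,\dots,x_n)=\sum_j\varrho(x_j)^2\mathcal R(x_j)+\sum_{i\ne j}\varrho(x_i)\varrho(x_j)G_\Sigma(x_i,x_j).\tag{1.2}$$

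Here $G_\Sigma$ is the Neumann Green function of $-\Delta+\beta$, $\mathcal R(x)=\lim_{y\to x}\big(G_\Sigma(y,x)+\frac4{\varrho(x)}\log d_g(x,y)\big)$, and boundary points vary along the boundary. The question behind such constructions is whether, and how, the evolution itself concentrates.

### Previous results

For planar domains the following is known.

* Solutions with $m<4\pi$ are global and bounded (Nagai–Senba–Yoshida [16]).
* Horstmann and Wang [10] obtained unbounded solutions for $m>4\pi$, $m\notin4\pi\mathbb N$. Their argument does not decide whether $T$ is finite.
* Finite-time blow-up is known for radial solutions in a disc with $m>8\pi$ (Herrero–Velázquez [9], Mizoguchi–Winkler [13]). Mao, Liu and Li [12] recently proved the sharp radial inequality $-F\le C\log(2+D)$. Fuest and Lankeit [7] obtained boundary blow-up in circular sectors by restricting radial solutions.
* Nagai, Senba and Suzuki [15] proved that an isolated blow-up point carries a Dirac mass of at least $\varrho(x)$. They proved that all blow-up points are isolated if $F$ stays bounded below or the solution is radial. They also conjectured that $4\pi$ is the critical mass for finite-time blow-up in every smooth domain; see [7]. For the state of knowledge on general blow-up points see Heihoff–Winkler [8].

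Much more is known for the parabolic–elliptic system $\tau=0$ [14, 17, 19]. That theory rests on the bound $|\frac d{dt}\int u\phi|\le C\|\phi\|_{C^2}$, which is not available for $\tau>0$.

### New results

**Theorem 1 (finite-time blow-up).** For every $m>0$ there is $K=K(\Sigma,g,\beta,\tau,m)$ such that every solution of mass $m$ with $F(u_0,v_0)<-K$ has $T<\infty$. Such data exist for every $m>m_c$.

**Theorem 2 (quantized collapse).** Let $(u,v)$ be any solution with $T<\infty$. Its blow-up set is a nonempty finite set $\{x_1,\dots,x_n\}$, and there are positive integers $k_j$ such that

$$u(t)\rightharpoonup\sum_{j=1}^nk_j\,\varrho(x_j)\,\delta_{x_j}+f\qquad\text{as }t\uparrow T.$$

Here $f\in L^1(\Sigma)$ is continuous and positive away from the $x_j$. Moreover $F(t)\ge-C(1+|\log(T-t)|)$.

**Theorem 3 (global solutions).** Suppose $T=\infty$.

(a) Every sequence $t_n\to\infty$ has a subsequence along which $u(t_n)$ converges either uniformly to the density of a steady state, or weakly to a finite sum $\sum k_j\varrho(x_j)\delta_{x_j}$ with positive integers $k_j$. In particular, $u$ is bounded if $m\notin m_c\mathbb N$.

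(b) For at least one sequence, the limit is either a steady state or $\sum\varrho(x_j)\delta_{x_j}$, where $(x_j)$ is a critical point of (1.2).

**Corollary 4.**

(i) Solutions of mass $m$ that blow up in finite time exist if and only if $m>m_c$.

(ii) If $\partial\Sigma\ne\emptyset$ and $4\pi<m\le8\pi$, every such solution blows up at a single boundary point, with mass exactly $4\pi$.

(iii) If $m\notin m_c\mathbb N$, then $T<\infty$ whenever $F(u_0,v_0)$ is below the infimum of $F$ over the steady states of mass $m$.

In planar domains bounded solutions converge to a steady state [6]. So for $m\notin4\pi\mathbb N$ every solution either converges to a steady state or undergoes a quantized collapse in finite time. We do not decide whether $k_j\ge2$ occurs; for $\tau=0$ in the plane it does [5].

### Method

Following Winkler [20], we bound $-F$ in terms of $D$. Without symmetry we obtain, in Section 3,
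$$-F\le C\log(2+DL),\qquad L=\log(e+\|u\|_2).$$
Heuristically, $L$ appears because a very concentrated bubble must drag its chemical field along, so a cluster of such bubbles dissipates very slowly.

The main new step, in Section 4, shows that extreme concentration cannot persist. A very concentrated bubble has mass almost exactly $8\pi$, yet it keeps attracting the positive background. This bounds $L$ for at least half of the times, which is enough for Theorem 1. It also gives $\int^T\sqrt D\,dt<\infty$, which replaces the missing parabolic–elliptic bound in the proof of Theorem 2.

## 2. Preliminaries

After a shift in time, the solution is smooth and positive at $t=0$. In Sections 2–5, constants $c,C$ depend only on $\Sigma,g,\beta,\tau,m$. Constants $C_*$ may also depend on the solution.

**Doubling.** If $\partial\Sigma=\emptyset$, let $S=\Sigma$. Otherwise let $S$ be the double of $\Sigma$. Reflected isothermal boundary charts give $S$ a smooth conformal structure, in which $g$ has a Lipschitz conformal factor. The even extensions of $u,v$ are $C^2$ in space and solve (1.1) on $S$. The quantities $m,F,D$ and the masses of boundary atoms are doubled.

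From now on we work on $S$, and $m,F,D$ refer to $S$. The unit of mass is then $8\pi$ at every point.

Let $d$ be the distance of a fixed smooth metric in the conformal class, and put $M(x,r)=\int_{B(x,r)}u$. There is $R_0>0$ such that each $\xi\in S$ is the origin of a conformal chart onto $B_{2R_0}\subset\mathbb R^2$ with
$$g=\omega|dx|^2,\qquad\omega(0)=1,\qquad\tfrac12\le\omega\le2,\qquad|\nabla\omega|\le C.$$
In a chart, derivatives and integrals are Euclidean, and we write
$$U=\omega u\mathbf 1_{B_{2R_0}},\qquad M(r)=\int_{B_r}U,\qquad\Gamma(x)=-\tfrac1{2\pi}\log|x|.$$

**Potentials.** The operator $G=(-\Delta+\beta)^{-1}$ on $S$ has a positive kernel $G(x,y)=\frac1{2\pi}\log\frac1{d(x,y)}+O(1)$. In particular $\|Gu\|_4\le C$. Interior elliptic estimates give, in any chart,
$$Gu=\Gamma*U+h,\qquad\|h\|_{C^{1,1/2}(B_{R_0})}\le C.\tag{2.1}$$
The second equation of (1.1) gives
$$w:=v-Gu=-\tau Gv_t,\qquad\|w\|_{H^2}\le C\sqrt D.\tag{2.2}$$
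Define
$$J^2=1+\int u|\nabla(\log u-Gu)|^2,\qquad L=\log(e+\|u\|_2).$$
For $q\ge2$, Hölder's inequality and the embedding $\|f\|_{2q}\le C\sqrt q\,\|f\|_{H^1}$ give $\int u|\nabla w|^2\le Cq\|u\|_2^{2/q}D$. Taking $q=2L$, we get
$$J^2\le1+CDL.\tag{2.3}$$

**Transport.** Since $u_t=\operatorname{div}(u\nabla(\log u-v))$, every Lipschitz function $\chi$ satisfies
$$\Big|\frac d{dt}\int u\chi\Big|\le\sqrt{mD}\,\|\nabla\chi\|_\infty,\qquad\Big|\frac d{dt}\Big(\int u\chi^2\Big)^{1/2}\Big|\le\sqrt D\,\|\nabla\chi\|_\infty.\tag{2.4}$$

**Lemma 2.1.** There is $\varepsilon_0\in(0,\min(m,2\pi))$ with the following property. If $0\le\chi\le1$ is a cutoff supported in a chart and $\mu:=\int_{\operatorname{supp}\chi}u\le\varepsilon_0$, then
$$\int\chi^2u^2\le C\mu\Big(D+\int u|\nabla\chi|^2\Big).$$

*Proof.* Let $\mathcal I=\int\chi^2|\nabla u|^2/u$. Expanding the square and integrating by parts,
$$D\ge\int\chi^2u|\nabla(\log u-v)|^2\ge\mathcal I-4\int u|\nabla\chi|^2+2\int\chi^2u\Delta v.$$
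Since $\Delta v\ge\tau v_t-u$, this gives $\mathcal I\le CD+4\int u|\nabla\chi|^2+3\int\chi^2u^2$. The Sobolev inequality gives
$$\int\chi^2u^2\le C\|\nabla(\chi u)\|_1^2\le C\mu\Big(\mathcal I+\int u|\nabla\chi|^2\Big).$$
For small $\mu$ the term $\int\chi^2u^2$ can be absorbed. ∎

Define the *concentration radius* $\lambda(x)=\lambda(x,t)$ by $M(x,\lambda(x))=\varepsilon_0$. It is continuous in $(x,t)$. Let $\lambda_{\min}=\min_x\lambda(x)$. Covering $S$, with bounded overlap, by balls of radius $c\lambda_{\min}$, we get from Lemma 2.1
$$\|u\|_2^2\le C(D+\lambda_{\min}^{-2}).\tag{2.5}$$

**Lemma 2.2.** Fix $p=1000$. Then $\log\|1/u(t)\|_p\le C_*+C\int_0^t(1+D)$.

*Proof.* Let $z=u^{-p/2}$. Integration by parts gives
$$\frac d{dt}\int z^2=-\frac{4(p+1)}p\int|\nabla z|^2+(p+1)\int z^2\Delta v.$$
We have $\Delta v\le\tau v_t+\beta v$, and $\|\tau v_t+\beta v\|_2\le C(1+\sqrt D)$ by (2.2). With $\|z\|_4^2\le C\|z\|_2\|z\|_{H^1}$ and Young's inequality, we get $\frac d{dt}\|z\|_2^2\le C(1+D)\|z\|_2^2$. ∎

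## 3. An energy–dissipation inequality without symmetry

In this section time is fixed. For a Lipschitz vector field $X$ put
$$k_X(x,y)=\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}.$$
By (2.1), in $B_{R_0}$ we have
$$\nabla U-U\nabla\Gamma*U=U\nabla(\log u-Gu)+U\nabla(h+\log\omega).\tag{3.1}$$
Test this with $X$ supported in $B_{R_0}$ and symmetrize, as in [17]. We obtain
$$\Big|\frac1{4\pi}\iint k_X\,U(x)U(y)-\int U\operatorname{div}X\Big|\le CJ\Big(\int U|X|^2\Big)^{1/2}.\tag{3.2}$$

**Proposition 3.1.** For all $\xi\in S$ and $r>0$,
$$|M(\xi,r)-8\pi|\le C\Big(\frac{\lambda(\xi)}r+r^2J^2\Big).$$

*Proof.* The left side is bounded, so we may assume that $\lambda(\xi)/r$ and $rJ$ are below any prescribed constant. Metric and coordinate balls are nested up to a fixed factor, so it suffices to estimate $M(r)$ in the chart at $\xi$. We have $M(\rho)\ge\varepsilon_0$ for $\rho=C\lambda(\xi)$. Put
$$\phi_r(x)=\min\Big(\frac{|x|}r,\frac{r^2}{|x|^2}\Big),\qquad Y(r)=\int U\phi_r.$$

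*Step 1.* We claim that, for every $r<R_0/2$,
$$M(r)\,|M(r)-8\pi|\le C\big(Y(r)+r^2J^2\big).\tag{3.3}$$
Take $X=x\chi(x/r)$, where $\chi=1$ on $B_1$ and $\chi$ is supported in $B_2$. Then $\operatorname{div}X=2\cdot\mathbf 1_{B_r}+O(\phi_r)$ and $|X|^2\le Cr^2\phi_r$. Also $k_X=1$ on $B_r\times B_r$.

For the other pairs assume $|y|\le|x|$, so $|x|\ge r$. If $|x|\le4r$, then $|k_X|\le C\le C'\phi_r(x)$. If $|x|>4r$, then $|k_X|\le|X(y)|/2r\le C\phi_r(y)$. So (3.2) gives (3.3).

*Step 2.* By Fubini, $\int_0^\infty Y(r)\,dr/r\le\frac32m$. Hence, given $\varepsilon>0$, there is $\Lambda$ such that every interval $[s,\Lambda s]$ contains a radius with $Y\le\varepsilon$. Choose such radii $r_1\in[\rho,\Lambda\rho]$ and $r_2\in[\varepsilon/(\Lambda J),\varepsilon/J]$. We may assume $r_1\le r\le r_2$.

Given $\delta>0$, (3.3) shows that $|M(r_i)-8\pi|\le\delta$ for $i=1,2$ if $\varepsilon$ is small. The neck $\{r_1<|x|<r_2\}$ then has mass at most $2\delta$.

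*Step 3.* Apply (3.2) with
$$X=x\phi,\qquad\phi=(\phi_r-\theta)_+,\qquad\theta=\frac{r_1}{\delta r}+\frac{r^2}{\delta^2r_2^2}.$$
The function $\phi$ is supported in $\{r_1/\delta\le|x|\le\delta r_2\}$. We have $\operatorname{div}X\le3\phi+\theta$ and $|X|^2\le r^2\phi$. The kernel $k_X$ vanishes unless one of the points, say $x$, is in the neck. There are three cases.

* If $|y|\le r_1$, then $k_X\ge(1-\delta)\phi(x)$.
* If $|y|\ge r_2$, then $|k_X|\le2\delta\phi(x)$.
* If $y$ is in the neck, then $|k_X|\le C(\phi_r(x)+\phi_r(y))$. When $|x|$ and $|y|$ differ by a factor of at least $2$, this is immediate. Otherwise it follows from $|\phi(x)-\phi(y)|\le C\phi_r(x)|x-y|/|x|$.

Since $M(r_1)/2\pi\ge4-\delta$, we get
$$(4-C\delta)\int U\phi-C\delta\,Y(r)\le3\int U\phi+m\theta+CrJ\Big(\int U\phi\Big)^{1/2},$$
with $C$ independent of $\delta$. Also $Y(r)\le\int U\phi+m\theta$. Fixing $\delta$ small, we conclude that
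$$Y(r)\le C(\theta+r^2J^2)\le C(\rho/r+r^2J^2).$$
Now use (3.3) and $M(r)\ge\varepsilon_0$. ∎

**Lemma 3.2.** There are constants $A\ge1$ and $c\in(0,1)$ such that the following holds with $r_0=c/J$. There are points $x_1,\dots,x_n$, with $0\le n\le m/7\pi$ and mutual distances at least $3r_0$, such that every $x$ with $\lambda(x)\le r_0/A$ satisfies
$$\lambda(x_i)\le\lambda(x)\quad\text{and}\quad d(x,x_i)\le2A\lambda(x)\qquad\text{for some }i.$$

*Proof.* Let $Z=\{\lambda\le r_0/A\}$. For $A$ large and $c$ small, Proposition 3.1 gives $M(x,A\lambda(x))>7\pi$ and $M(x,4r_0)<9\pi$ on $Z$.

Choose $x_i$ successively to minimize $\lambda$ on $Z\setminus\bigcup_{j<i}B(x_j,3r_0)$. The balls $B(x_i,r_0)$ are disjoint and have mass above $7\pi$, so the process stops after at most $m/7\pi$ steps.

For $x\in Z$, take the first $i$ with $d(x,x_i)<3r_0$. Then $\lambda(x_i)\le\lambda(x)$. The balls $B(x,A\lambda(x))$ and $B(x_i,A\lambda(x_i))$ lie in $B(x_i,4r_0)$ and each has mass above $7\pi$, so they intersect. ∎

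**Proposition 3.3.** We have $\displaystyle F\ge\mathcal E(u):=\int u\log u-\frac12\int u\,Gu\ge-C(1+\log J)$.

The truncation at mass $8\pi$ in the proof has a radial precedent in [12, 13].

*Proof.* First, $F-\mathcal E=\frac12\int(|\nabla w|^2+\beta w^2)\ge0$.

Let $a_i=u\mathbf 1_{B(x_i,\rho_i)}$, where $\rho_i\le r_0$ is the largest radius with $\int a_i\le8\pi$. Let $b=u-\sum a_i$. Since $G\ge0$ and the supports of the $a_i$ are $r_0$-separated,
$$\frac12\int u\,Gu\le\frac12\sum_i\int a_iGa_i+\int b\,Gu+C(1+\log J).\tag{3.4}$$

The logarithmic Hardy–Littlewood–Sobolev inequality [3] says that a bounded, compactly supported $f\ge0$ on $\mathbb R^2$ with mass $\mu>0$ satisfies
$$\int f\log f+\frac2\mu\iint f(x)f(y)\log|x-y|\ge\mu\log\frac\mu{e\pi}.$$
Apply it to $\omega a_i$ and multiply by $\mu/8\pi\le1$. Using $f\log f\ge-1/e$, we get
$$\frac12\int a_iGa_i\le\int a_i\log a_i+C.\tag{3.5}$$

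Next, $Gu\le C+C\log_+(1/\lambda)+P$, where
$$P(x)=\frac1{2\pi}\int_{B(x,\lambda(x))}\log_+\frac1{d(x,y)}\,u(y)\,dy.$$
As in [2], Jensen's inequality and $\varepsilon_0\le2\pi$ give $e^{P(x)}\le\varepsilon_0^{-1}\int\max(1,1/d(x,y))\,u(y)\,dy$. Hence $\int e^P\le C$. Since $bP\le b\log b+e^P$,
$$\int b\,Gu\le\int b\log b+C+C\int b\log_+\frac1\lambda.\tag{3.6}$$

For $\rho\le r_0$ we have
$$\int_{B(x_i,\rho)}b=(M(x_i,\rho)-8\pi)_+\le C(\rho J)^{2/3}.$$
Indeed, if the middle term is positive, then $\lambda(x_i)\le\rho$, and we apply Proposition 3.1 with $r=\rho^{1/3}J^{-2/3}\ge\rho$. By Lemma 3.2, $2A\lambda(x)\ge\min(r_0,\min_id(x,x_i))$ for all $x$. Therefore
$$\int b\log_+\frac1\lambda\le m\log\frac{2A}{r_0}+Cn\int_0^{r_0}(\rho J)^{2/3}\frac{d\rho}\rho\le C(1+\log J).$$
The functions $a_i$ and $b$ live on disjoint sets, so their entropies add up to $\int u\log u$. Combining (3.4)–(3.6) finishes the proof. ∎

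## 4. Extreme concentration cannot persist

**Proposition 4.1.** There is a constant $C_1$ with the following property. Let $I\subset[0,T)$ be a compact interval, and let $N\ge2$ satisfy
$$|I|\ge1/N,\qquad\int_ID\le N|I|,\qquad\sup_I\|1/u\|_p\le N.$$
Then $L\le C_1\log N$ on a subset of $I$ of measure at least $|I|/2$.

Put $\kappa=1/p=10^{-3}$. For small $\sigma>0$, let $E_\sigma$ be the set of $t\in I$, $t\ge\sigma$, with the following properties.

* **(E1)** $\int_{t-\sigma}^tD\le\sigma^{1-\kappa}$, $\ J(t)^2\le\sigma^{-\kappa}$, and $\|1/u(t-\sigma)\|_p\le\sigma^{-\kappa}$.
* **(E2)** $\lambda_{\min}(t)\le\sigma^3$.
* **(E3)** For every $x$ with $\lambda(x,t)<\sigma^{2/3}$ there is $y$ with $d(x,y)\le\sigma^{3/5}$ and $\lambda(y,t)\le\sigma^3$.

The set $E_\sigma$ is compact.

**Lemma 4.2.** For all sufficiently small $\sigma$, $\ |E_\sigma|\le C(|I|+\sigma)/\log(1/\sigma)$.

*Proof.* Write $E=E_\sigma$. For $t\le\max E$, let $\eta(t)\ge0$ be the smallest number with $t+\eta(t)\in E$. Consider the Marcinkiewicz integral (cf. [18, Ch. I])
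$$\mathcal M(t_*)=\int_{t_*-\sigma}^{t_*}\frac{\eta(t)}{(t_*-t)^2}\,dt,\qquad t_*\in E.$$
If $t_*\in E$ and $t_*>t$, then $t_*-t\ge\eta(t)$. So Tonelli's theorem gives $\int_E\mathcal M\le|I|+\sigma$. It therefore suffices to prove
$$\mathcal M(t_*)\ge c\log(1/\sigma)\qquad\text{for every }t_*\in E.\tag{4.1}$$

Fix $t_*\in E$ and a point $\xi$ with $\lambda(\xi,t_*)\le\sigma^3$. We work in the chart at $\xi$, at times $t\in[t_*-\sigma,t_*]$. Set
$$\gamma=\tfrac1{50},\qquad r=\sigma^{1/2+\gamma},\qquad R=\sigma^{1/2-\gamma},\qquad s_0=\sigma^{1+\gamma}.$$

*Step 1: the distribution of mass.* Proposition 3.1 gives
$$|M(\rho,t_*)-8\pi|\le C\rho^2\sigma^{-\kappa}\qquad(\sigma\le\rho\le R_0).\tag{4.2}$$
By (E1), $\int_{t_*-\sigma}^{t_*}\sqrt D\le\sigma^{1-\kappa/2}$. The second inequality in (2.4), with an annular cutoff, gives
$$\mu(t):=\int_{r/2\le|x|\le2R}U\le C\big(R^2\sigma^{-\kappa}+r^{-2}\sigma^{2-\kappa}\big)\le C\sigma^{1-3\gamma}.\tag{4.3}$$
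The first inequality in (2.4) gives, for $\sigma^{3/4}\le\rho\le\sigma^{1/4}$,
$$|M(\rho,t)-8\pi|\le C\big(\rho^2\sigma^{-\kappa}+\rho^{-1}\sigma^{1-\kappa/2}\big)\le C\sigma^{1/4-\gamma}.\tag{4.4}$$

In particular $\lambda(\xi,t)\le C\sigma^{3/4}<\sigma^{2/3}$. For $t'\in E\cap[t_*-\sigma,t_*]$, take the point $y$ given by (E3) for $x=\xi$. Then $B(y,\sigma)\subset B_r$, and Proposition 3.1 at $y$ gives
$$M(r,t')\ge8\pi-C\sigma^{2-\kappa}.\tag{4.5}$$

*Step 2: the effective equation.* Let $\phi(x,t)$ be smooth, supported in $B_R$ and constant on $B_r$, with $|\nabla\phi|\le C/r$ and $|\nabla^2\phi|\le C/r^2$. We claim that
$$\frac d{dt}\int U\phi=\int U\Big(\phi_t+\Delta\phi-\frac{4x}{|x|^2}\cdot\nabla\phi\Big)+O\big(\sigma^{1/8}(1+D)\big).\tag{4.6}$$

The left side equals $\int U(\phi_t+\omega^{-1}\Delta\phi+X\cdot\nabla v)$, where $X=\omega^{-1}\nabla\phi$ is supported in $\mathcal N=\{r\le|x|\le R\}$. Split $U=U_1+U_2+U_3$ according to whether $|x|\le\sigma^{3/4}$, $\sigma^{3/4}<|x|<\sigma^{1/4}$, or $|x|\ge\sigma^{1/4}$. Then $v=\sum_i\Gamma*U_i+h+w$.

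On $\mathcal N$, (4.4) and (2.1) give
$$\Big|\nabla\Gamma*U_1+\frac{4x}{|x|^2}\Big|+|\nabla\Gamma*U_3|+|\nabla h|\le\frac{C\sigma^{1/4-\gamma}}r.$$
The contribution of $U_2$ is $-\frac1{4\pi}\iint k_XU_2U_2$. Here $|k_X|\le Cr^{-2}$, the kernel vanishes unless one point is in $\mathcal N$, and $\int U_2\le C\sigma^{1/4-\gamma}$ by (4.4). Replacing $\omega^{-1}$ by $1$ in the main terms costs at most $C\mu Rr^{-2}$. Together these errors are at most
$$C\mu r^{-2}\sigma^{1/4-\gamma}\le C\sigma^{1/4-6\gamma}.$$

For $w$, use $\|U\|_{L^{4/3}(\mathcal N)}\le\mu^{1/2}\|U\|_{L^2(\mathcal N)}^{1/2}$, Lemma 2.1 and $\|\nabla w\|_4\le C\sqrt D$:
$$\int U|X||\nabla w|\le Cr^{-1}\mu^{3/4}(D+\mu r^{-2})^{1/4}\sqrt D\le C\sigma^{1/4-9\gamma/2}(1+D).$$
Since $\frac14-6\gamma>\frac18$, this proves (4.6). By (E1), the time integral of the error in (4.6) is $O(\sigma^{11/10})$.

*Step 3: two test functions.* If $\phi=\psi(z)$ with $z=|x|^2/4s$ and $s=\text{const}-t$, then
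$$\phi_t+\Delta\phi-\frac{4x}{|x|^2}\cdot\nabla\phi=\frac1s\mathcal A\psi,\qquad\mathcal A\psi:=z\psi''+(z-1)\psi'.$$
Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. For $a>0$ put
$$\psi_a(z)=c_a\int_z^\infty\zeta(y/a)\,ye^{-y}\,dy,$$
with $c_a$ chosen so that $\psi_a=1$ on $[0,a]$. Then $c_a\to1$ as $a\to0$, and
$$\mathcal A\psi_a=-c_aa^{-1}\zeta'(z/a)z^2e^{-z}\le0.$$
Fix $a$ so small that $\psi:=\psi_a$ satisfies $\mathcal A\psi\ge-\frac14\mathbf 1_{[a,2a]}$ everywhere and $\psi\ge\frac34$ on $[0,2a]$. Let $\varphi=\psi_{a/4}$.

On $[a,\infty)$, the ratio $\psi/\varphi$ is a constant times the average of $\zeta(y/a)$ over $y>z$ with weight $ye^{-y}$. So it is nondecreasing, and it exceeds $1$ at $z=a$. Hence $\psi\ge\varphi$ everywhere and $\psi-\varphi\ge c$ on $[a,2a]$. It follows that
$$\tfrac14\mathbf 1_{[a,2a]}(z)\le\big(\tfrac12+C\theta\big)\big(\psi(z)-\varphi(z/\theta)\big)\qquad(z\ge0,\ 0<\theta\le1).\tag{4.7}$$
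Indeed, the last factor is at least $\psi-\varphi$, and for small $\theta$ it is at least $\frac12$ on $[a,2a]$.

Let $\chi$ be a radial nonincreasing cutoff, equal to $1$ on $B_{1/2}$ and supported in $B_1$. For $s_0\le s\le2\sigma$ write
$$\langle f\rangle(s,t)=\int U(x,t)\,f(|x|^2/4s)\,\chi(x/R)\,dx.$$
For $f=\psi$ or $\varphi$, the test function is admissible in (4.6) and equals $1$ on $B_r$, because $r^2/s_0=\sigma^\gamma$ is small. Terms with derivatives of $\chi$ are $O(\sigma^{10})$, because $z\ge\sigma^{-2\gamma}/32$ on their support. So, when $s=\text{const}-t$,
$$\frac d{dt}\langle f\rangle=\frac1s\langle\mathcal Af\rangle+O\big(\sigma^{1/8}(1+D)\big).\tag{4.8}$$

*Step 4: the excess mass.* Put
$$s=t_*-t+s_0,\qquad\theta=\frac{\eta(t)+s_0}s\le1.$$
Integrate (4.8) for $\varphi$ from $t$ to $t'=t+\eta(t)\in E$, with the scale decreasing from $\theta s$ to $s_0$. Since $\mathcal A\varphi\le0$, (4.5) gives
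$$\langle\varphi\rangle(\theta s,t)\ge8\pi-C_2\sigma^{11/10}.$$
Therefore
$$H(t):=\langle\psi\rangle(s,t)-8\pi+C_2\sigma^{11/10}\ \ge\ \langle\psi\rangle(s,t)-\langle\varphi\rangle(\theta s,t)\ \ge0.$$
Let $Q(t)$ be the mass of the annulus $\{a\le|x|^2/4s\le2a\}$. By (4.7), $\frac14Q\le(\frac12+C\theta)H$. So (4.8) for $\psi$ gives
$$H'\ge-\frac{1/2+C\theta}sH-C\sigma^{1/8}(1+D).$$
We have $\int dt/s\le\log(2\sigma^{-\gamma})$ and $\int\theta\,dt/s\le1+\mathcal M(t_*)$. By (4.2) and the layer-cake formula, $H(t_*)\le C\sigma^{1+\gamma-\kappa}$. Gronwall's inequality now gives
$$Q(t_*-\sigma)\le CH(t_*-\sigma)\le C\sigma^{1+\gamma/2-\kappa}e^{C\mathcal M(t_*)}.$$

At time $t_*-\sigma$ the annulus has area comparable to $\sigma$. Hölder's inequality and (E1) give
$$Q(t_*-\sigma)\ge\frac{c\,\sigma^{1+1/p}}{\|1/u(t_*-\sigma)\|_p}\ge c\,\sigma^{1+2\kappa}.$$
Since $\gamma/2>3\kappa$, the last two inequalities prove (4.1). ∎

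*Proof of Proposition 4.1.* Call $t\in I$ *good* if it is not in the first eighth of $I$ and $\int_{t-s}^tD\le8Ns$ whenever $[t-s,t]\subset I$. By the one-sided maximal inequality, the good times have measure at least $\frac34|I|$.

Let $t$ be good, with $L=L(t)>C_1\log N$, where $C_1$ is large. Then $D(t)\le8N$. By (2.3) and (2.5),
$$J(t)^2\le CNL,\qquad\lambda_{\min}(t)\le e^{-L/2}.$$
Put $\sigma_k=\exp(-5^k)$. Consider the $\lfloor m/7\pi\rfloor+1$ largest integers $k$ with $5^k\le L/6$; they all satisfy $5^k\ge cL$. For $C_1$ large, each of them has $\sigma_k\le|I|/8$ and $\sigma_k^{2/3}\le r_0/A$, and (E1) and (E2) hold at $t$ with $\sigma=\sigma_k$.

The intervals $(\sigma_k^3,\sigma_k^{2/3})$ are disjoint. So one of them contains none of the numbers $\lambda(x_i)$ from Lemma 3.2. For that $k$, Lemma 3.2 gives (E3).

Thus $t\in E_{\sigma_k}$ for some $k$ with $5^k\ge cC_1\log N$. By Lemma 4.2, the set of all such $t$ has measure at most
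$$C|I|\sum_{5^k\ge cC_1\log N}5^{-k}\le\frac{|I|}4$$
if $C_1$ is large. ∎

## 5. Proof of Theorem 1

Let $y=-F$, a nondecreasing function of $t$. By Proposition 3.3 and (2.3), there are $K\ge1$ and $c_0>0$, independent of the solution, such that
$$y\ge K\quad\Longrightarrow\quad DL\ge e^{c_0y}.$$
Let $I=[t_1,t_2]$ satisfy $y(t_1)\ge K$ and $\int_ID\le1$. By Lemma 2.2, Proposition 4.1 applies with $\log N=C_*(1+t_2+y(t_1))+\log_+(1/|I|)$. Hence
$$\int_ID\ge\frac{|I|\,e^{c_0y(t_1)}}{C_*\big(1+t_2+y(t_1)+\log_+(1/|I|)\big)}.\tag{5.1}$$

Suppose first that $y(t)\to\infty$ as $t\to T$. For large integers $k$, let $t_k$ be the first time with $y=k$, and put $\delta_k=t_{k+1}-t_k$. Either $\delta_k\le e^{-k}$, or $\log_+(1/\delta_k)\le k$ and we use (5.1) on $[t_k,t_{k+1}]$. In both cases
$$\delta_k\le C_*e^{-ck}(1+t_{k+1}).$$
Thus $1+t_{k+1}\le(1-C_*e^{-ck})^{-1}(1+t_k)$ for large $k$. The infinite product converges, so $T=\lim t_k<\infty$ and $T-t_k\le C_*e^{-ck}$.

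Consequently every solution with $T<\infty$, whether or not $y$ is bounded, satisfies
$$\int_0^tD=y(t)-y(0)\le C_*(1+|\log(T-t)|).\tag{5.2}$$

Now suppose $y(0)\ge K$ and $T=\infty$. By the above, $y$ is bounded, so $\int_t^{2t}D\to0$. This contradicts (5.1) for $I=[t,2t]$. Hence $T<\infty$.

Finally, let $m>8\pi$. Take a smooth $u_0\ge0$ of mass $m$, supported in a ball of radius $\varepsilon$, with $u_0\le C\varepsilon^{-2}$. If $S$ is a double, take $u_0$ even and centred on $\partial\Sigma$. With $v_0=Gu_0$,
$$F=\mathcal E(u_0)\le\Big(2m-\frac{m^2}{4\pi}\Big)\log\frac1\varepsilon+C\to-\infty\qquad(\varepsilon\to0).\qquad∎$$

## 6. Regularity and quantization

From now on all constants may depend on the solution. Uniformly in $t<T$, $x$ and $r$,
$$\|v(t)\|_2\le C,\qquad\int_{B(x,r)}|\nabla v(t)|\le Cr.\tag{6.1}$$
This follows from Duhamel's formula on $\Sigma$ and the standard bounds for the Neumann heat semigroup,
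$$\|e^{s\Delta}\|_{L^1\to L^2}\le C(1+s^{-1/2}),\quad\|\nabla e^{s\Delta}\|_{L^1\to L^1}\le Cs^{-1/2},\quad\|\nabla e^{s\Delta}\|_{L^1\to L^\infty}\le Cs^{-3/2},$$
since $\int_0^\infty\min(s^{-1/2},r^2s^{-3/2})\,ds=4r$.

In charts we use the rescalings
$$u_n=\rho_n^2u(y_n+\rho_nx,\,t_n+\rho_n^2s),\qquad v_n=v(y_n+\rho_nx,\,t_n+\rho_n^2s)-\text{const}.$$
We need the following consequence of linear parabolic theory.

**(R)** If $u_n$ and $\nabla v_n$ are uniformly bounded on a backward cylinder, then they are uniformly Hölder continuous on smaller cylinders with the same top, and the $u_n$ satisfy a uniform Harnack inequality there.

Indeed, the term $\rho_n^2\beta v$ in the rescaled equation is $O(\rho_n)$ by (6.1). Testing that equation with a cutoff shows that $v_n$ is bounded for a suitable choice of the constant. Interior $L^q$ estimates then apply to $v_n$, and the De Giorgi–Nash–Moser theory applies to $u_n$.

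**Lemma 6.1.** There are $\varepsilon_1,\bar r,C>0$ with the following property. If $r\le\bar r$, $r^2\le t<T$, and $M(x,r)\le\varepsilon_1$ throughout $[t-r^2,t]$, then $q:=\sqrt u+|\nabla v|$ satisfies $q(x,t)\le C/r$.

*Proof.* Otherwise there are cylinders with centres $(x_n,t_n)$, radii $r_n\to0$ and masses tending to $0$, such that $r_nq(x_n,t_n)\to\infty$. On each closed cylinder maximize
$$q(x,t)\big(r_n-\max(d(x,x_n),\sqrt{t_n-t})\big),$$
and rescale at the maximum point with $\rho_n=1/q$.

The rescaled $q$ equals $1$ at the origin and is uniformly bounded on backward cylinders that exhaust $\mathbb R^2\times(-\infty,0]$. By (R) and the vanishing mass, $u_n\to0$ locally uniformly. Along a subsequence, $\nabla v_n$ converges to a bounded ancient solution of a heat equation. This limit is a constant vector of length $1$, which contradicts the scale-invariant bound (6.1) on large balls. ∎

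Fix a chart. Suppose that times $t_n$ and radii $r_n\le\min(1,\sqrt{t_n})$ satisfy
$$\int_{t_n-s}^{t_n}D\le\frac{Cs}{r_n^2}\qquad(0<s\le r_n^2).\tag{6.2}$$
A *limit at scale* $\rho_n\to0$ is a vague limit on $\mathbb R^2$, along a subsequence, of the measures $\rho_n^2U(y_n+\rho_nx,t_n)\,dx$, for some centres $y_n\to0$. Call $a$ a *concentration mass* if $a\delta_0$ is a limit at some scale $o(r_n)$.

By a diagonal argument, the mass of any atom of a limit at a scale $O(r_n)$ is a concentration mass. If $r_n\equiv1$, so is the mass at the origin of a weak limit of $u(t_n)$.

**Lemma 6.2.** Every concentration mass is an integer multiple of $8\pi$.

For exact steady states this goes back to Li and Shafrir [11].

*Proof.* Let $\varepsilon_2=\varepsilon_1/2$. By (2.4), (6.2) and Lemma 6.1, for $\rho\le cr_n$,
$$\int_{B_\rho(y)}U(t_n)\le\varepsilon_2\quad\Longrightarrow\quad q\le C/\rho\ \text{ on }B_{c\rho}(y)\times[t_n-c^2\rho^2,t_n].\tag{6.3}$$
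Also $D(t_n)\le Cr_n^{-2}$. At time $t_n$ put $f=\omega(\tau v_t+\beta v)$ and $j=\nabla U-U\nabla v$. In the chart,
$$-\Delta v=U-f,\qquad\|f\|_2+\|j\|_1\le C/r_n.\tag{6.4}$$

*Structure of limits.* Let $\mu$ be a limit at a scale $o(r_n)$, and let $Z$ be its finite set of atoms of mass at least $\varepsilon_2$. By (6.3) and (R), along a subsequence the rescaled $U$ and $\nabla v$ converge locally uniformly off $Z$. In particular $\mu$ has no other atoms.

By (6.1) and (6.4), the rescaled $v$, minus constants, converge in $L^1_{\rm loc}$ to a function $V$ with $-\Delta V=\mu$ and $\int_{B_R}|\nabla V|\le CR$. The harmonic field $\nabla V-\nabla\Gamma*\mu$ satisfies a bound of the same form, so it vanishes by the mean value property.

By (6.4), the density $W$ of $\mu$ satisfies $\nabla W=W\nabla V$ off $Z$. Thus $W=\alpha e^V$ for a constant $\alpha\ge0$. If some atom $z$ has mass at least $8\pi$, then $e^V\ge c|x-z|^{-4}$ near $z$. Since $\mu$ is finite, this forces $\alpha=0$, and $\mu$ is purely atomic.

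*Pohozaev identity.* For discs with any centre, taken as the origin, (6.4) gives
$$\Pi_n(r):=r\int_{\partial B_r}\Big(|\partial_rv|^2-\tfrac12|\nabla v|^2+U\Big)-2\int_{B_r}U=\int_{B_r}x\cdot(f\nabla v+j).\tag{6.5}$$
If $R_n=o(r_n)$, the integral of $x\cdot(f\nabla v+j)$ over any subset of $B_{R_n}$ on which $|x||\nabla v|\le C$ is $O(R_n/r_n)=o(1)$.

*Induction.* Let $a\delta_0$ be a limit at scale $R_n=o(r_n)$, with centres $y_n$. We use induction on $\lfloor2a/\varepsilon_2\rfloor$. If $a<\varepsilon_2$, then $a=0$ by the structure of limits.

Let $a\ge\varepsilon_2$. Among discs with centre in $\overline B_{R_n}(y_n)$ and mass $a-\varepsilon_2/2$, choose one of least radius $\rho_n$. Then $\rho_n=o(R_n)$ and its centre is $y_n+o(R_n)$. Take that centre as the origin. The limit at scale $R_n$ is still $a\delta_0$, so
$$\Pi_n(R_n)\to P(a):=\frac{a^2}{4\pi}-2a.$$
The annulus $\{\rho_n\le|x|\le2R_n\}$ has mass tending to $\varepsilon_2/2$. By (6.3), $|x||\nabla v|\le C$ for $2\rho_n\le|x|\le R_n$.

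Let $\mu$ be a limit at scale $\rho_n$. If $\mu$ has no atoms, then $|x||\nabla v|\le C$ on all of $B_{R_n}$. So (6.5) gives $P(a)=0$, that is, $a=8\pi$.

Otherwise, by minimality of $\rho_n$, each atom of $\mu$ has mass at most $a-\varepsilon_2/2$. By induction each is a positive multiple of $8\pi$. Hence $\mu$ is purely atomic, and its total mass $a'$ is a positive multiple of $8\pi$. By (6.5), $\lim_n\Pi_n(\Lambda\rho_n)=P(a)$ for every large $\Lambda$. Since $\nabla V=\nabla\Gamma*\mu$, the left side tends to $P(a')$ as $\Lambda\to\infty$. As $a\ge a'\ge8\pi$ and $P$ is strictly increasing there, $a=a'$. ∎

## 7. Proofs of Theorems 2 and 3 and Corollary 4

### Proof of Theorem 2

The energy bound is (5.2).

*Convergence and finiteness.* For $k\ge k_0$, let $d_k$ be the integral of $D$ over $[T-4^{-k},T-4^{-k-1}]$. By (5.2), $\sum_{j\le k}d_j\le Ck$. Hence
$$\int_{T-4^{-k_0}}^T\sqrt D\le\sum_k2^{-k}\sqrt{d_k}<\infty.$$
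By (2.4), $u(t)$ converges weakly to a measure $\mu_T$.

Let $Z$ be the finite set of atoms of $\mu_T$ of mass at least $\varepsilon_1$. These are blow-up points. Near any other point, Lemma 6.1 bounds $u$ and $\nabla v$ up to time $T$. So $Z$ is the blow-up set, and it is nonempty. By (R), $\mu_T$ has a continuous positive density $f$ off $Z$.

It remains to show that $a=\mu_T(\{\xi\})$ is a multiple of $8\pi$ for each $\xi\in Z$.

*Good scales.* We have
$$\sum_{k\le n}\sum_{j\ge0}2^{-j}d_{k+j}\le C\sum_{j\ge0}2^{-j}(n+j)\le C'n.$$
So there are a constant $C$ and infinitely many $k$ such that $d_{k+j}\le C2^j$ for all $j\ge0$. For these $k$, put $\rho_k=2^{-k}$ and, in the chart at $\xi$,
$$\mu_k(s)=\rho_k^2U(\rho_kx,T+\rho_k^2s)\,dx\qquad(-1\le s<0).$$
Let $\mu_k(0)$ be the corresponding rescaling of $\mu_T$.

Let $\chi\in C_c^1(\mathbb R^2)$. By (2.4), the functions $s\mapsto\int\chi\,d\mu_k(s)$ are uniformly Hölder continuous on compact subsets of $[-1,0)$. Their variation on $[-4^{-i},0]$ is at most $C2^{-i/2}\|\nabla\chi\|_\infty$ for every $i\ge0$. So a subsequence converges vaguely, uniformly in $s$, to a continuous family $\mu(s)$ with $\mu(0)=a\delta_0$. Taking cutoffs at radius $R$, we get
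$$\mu(s)(\mathbb R^2)=a,\qquad\mu(s)(\{|x|\ge R\})\le C/R.\tag{7.1}$$

*The limit is purely atomic.* We use the strong maximum principle, in the spirit of Suzuki's "residual vanishing" for $\tau=0$ (cf. [19]). The set
$$\mathcal O=\{(x,s):-1<s\le0,\ \mu(s)(\{x\})<\varepsilon_1\}$$
is relatively open. By Lemma 6.1 and (R), the rescaled densities converge locally uniformly on $\mathcal O$ to a continuous density $W$. By the Harnack inequality and continuity, if $W(x,s)=0$ at a point of $\mathcal O$, then $W$ vanishes on some set $B_\varepsilon(x)\times(s-\varepsilon,s]$.

By (7.1), $\mathcal O$ contains $\{|x|>R\}\times(-1,0]$ for large $R$. Since $W(x,0)=0$ for $x\ne0$, $W$ vanishes on this whole region. For each fixed $s$, the zero set of $W(\cdot,s)$ is then nonempty, open and closed in the slice of $\mathcal O$. That slice is the plane minus a finite set, so it is connected. Hence $\mu(s)$ is a finite sum of atoms for every $s\in(-1,0]$.

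*Quantization.* Since $d_k\le C$, the maximal inequality provides $s_k\in[-\frac12,-\frac14]$ such that $t_k=T+\rho_k^2s_k$ satisfies (6.2) with $r_k=\rho_k/2$. We may assume $s_k\to s$. Then $\mu_k(s_k)\to\mu(s)$. By Lemma 6.2, every atom of $\mu(s)$ is a multiple of $8\pi$. By (7.1), so is $a$. Returning from $S$ to $\Sigma$ halves the boundary atoms. ∎

### Proof of Theorem 3

By Theorem 1, $F\ge-K$ for all times. So $\int_0^\infty D<\infty$.

(a) Pass to a subsequence with $u(t_n)\rightharpoonup\mu$. By (2.4), this convergence holds uniformly over the time intervals $[t_n-2,t_n]$. By the maximal inequality, choose $t_n'\in[t_n-1,t_n]$ with
$$\sup_{0<s\le1}\frac1s\int_{t_n'-s}^{t_n'}D\to0.$$
Then $D(t_n')\to0$, and $v(t_n')\to G\mu$ in $L^1$ by (2.2).

Let $Z$ be the set of atoms of $\mu$ of mass at least $\varepsilon_1$. By Lemma 6.1 and (R), $u(t_n)$, $u(t_n')$ and $\nabla v(t_n')$ converge locally uniformly off $Z$. Since $D(t_n')\to0$, the density of $\mu$ on the connected set $S\setminus Z$ is $\alpha e^{G\mu}$ for a constant $\alpha\ge0$.

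If $Z=\emptyset$, the convergence is uniform and the limit is a steady state. Otherwise Lemma 6.2, with $r_n=1$, shows that all atoms are multiples of $8\pi$. Then $e^{G\mu}$ is not integrable, so $\alpha=0$.

(b) By Lemma 2.2 and Proposition 4.1, $L\le Cn$ on at least half of $[n,2n]$. That half contains a time $t_n$ with $D(t_n)\le\frac2n\int_n^{2n}D$. Then $DL\to0$ along $t_n$, so $J(t_n)\to1$ by (2.3).

Apply (a), and suppose that the limit $\mu$ is atomic. At an atom $x_j$ we have $\lambda(x_j,t_n)\to0$. By Proposition 3.1 its mass on $S$ is exactly $8\pi$.

Take a chart at $x_j$ that contains no other atom; at a point of $\partial\Sigma$, take a reflected boundary chart. Test (3.1) with a compactly supported field equal to a constant vector $e$ near $0$. At a boundary point take $e$ tangential, so that $\partial_e\omega$ is continuous.

The left side tends to $0$, because $\operatorname{div}X$ and $k_X$ are bounded and vanish near the atom. The first term on the right tends to $0$ because $J\to1$. By (2.1), $h\to G\mu+4\log|x|$ in $C^1$ near $0$. Thus
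$$\partial_e\big(G\mu+4\log|x|+\log\omega\big)(0)=0.$$
On $\Sigma$ we have $G\mu=\sum_i\varrho(x_i)G_\Sigma(\cdot,x_i)$. In the chart,
$$\mathcal R(x)=\lim_{y\to x}\Big(G_\Sigma(y,x)+\frac4{\varrho(x)}\log|x-y|\Big)+\frac2{\varrho(x)}\log\omega(x).$$
By symmetry of $G_\Sigma$, the derivative of (1.2) with respect to $x_j$ in the direction $e$ is $2\varrho(x_j)$ times the vanishing quantity above. So $(x_j)$ is a critical point. ∎

### Proof of Corollary 4

We return to masses on $\Sigma$. Blow-up for $m>m_c$ is Theorem 1. If $T<\infty$, Theorem 2 and $f>0$ give $m>\sum k_j\varrho(x_j)\ge m_c$. This proves (i) and (ii). (The observation that a positive background excludes blow-up at the critical mass also appears in [4].)

For (iii), suppose $T=\infty$. By Theorem 3, $u(t_n)$ converges uniformly to a steady density $u_\infty$ along some sequence. Then
$$F(u_0,v_0)\ge\lim_n\mathcal E(u(t_n))=F(u_\infty,Gu_\infty),$$
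which contradicts the hypothesis. ∎
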